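\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\bgs}{{\textstyle\bigodot}}
\newcommand{\ug}{\mathbf{U}}
\newcommand{\sug}{\mathbf{SU}}
\newcommand{\sog}{\mathbf{SO}}
\newcommand{\spg}{\mathbf{Sp}}

\begin{document}

\title[Killing tensors on K\"ahler and Sasakian manifolds]{Killing tensors on Calabi--Yau manifolds and on manifolds of general type}
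\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study symmetric Killing and conformal Killing tensors of arbitrary rank on compact K\"ahler and Sasakian manifolds. The Killing equation is written in terms of the characteristic connection and restricted to complex null directions. The component of lowest weight of a solution then prolongs to a holomorphic tensor field.

It is shown that all Killing tensors, and all trace-free conformal Killing tensors, are parallel for every Ricci-flat K\"ahler metric. The same holds for every K\"ahler metric on a manifold of general type, or on a manifold with vanishing first Chern class and finite fundamental group. This extends Bochner's theorem on Killing vectors to all ranks on Calabi--Yau manifolds, and Kolokoltsov's theorem on surfaces of higher genus to all complex dimensions. In particular, the only polynomial integrals of the geodesic flow of a K\"ahler metric on a K3 surface are the polynomials in the energy.

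On compact $\eta$-Einstein Sasakian manifolds of negative or null type, the Killing tensors are found to be exactly the symmetric tensors parallel for the connection with skew-symmetric torsion.

\vskip5pt\centerline{\small\textbf{MSC classification}: 53C55, 53C25, 37J30}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The sphere and the torus carry many metrics whose geodesic flows have a nontrivial first integral polynomial in the velocities. Ellipsoids and Liouville tori are the standard examples. The remaining closed orientable surfaces carry none. This theorem of Kolokoltsov \cite{Kol}, which followed Kozlov's result on analytic integrals \cite{Koz}, holds for every metric and for integrals of every degree. Homogeneous polynomial integrals are the same as symmetric {\it Killing tensors}. For those of rank one there is a second classical obstruction, valid in all dimensions: by Bochner's theorem \cite{Bo}, a Killing vector field on a compact manifold of nonpositive Ricci curvature is parallel.

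Two questions arise. Does Kolokoltsov's theorem have a counterpart in higher dimensions? And can a compact Ricci-flat manifold, which has no nonparallel Killing vectors, have nonparallel Killing tensors of higher rank?

The known results leave both questions open. Taimanov's obstructions \cite{Ta} concern complete integrability and the fundamental group. Dairbekov and Sharafutdinov \cite{DS}, and later Heil, Moroianu and Semmelmann \cite{HMS}, proved that trace-free conformal Killing tensors on compact manifolds of nonpositive {\it sectional} curvature are parallel. This is the closest earlier theorem, but its hypothesis excludes all simply connected compact manifolds and all nonflat Ricci-flat metrics. Kruglikov and Matveev \cite{KM} showed that a generic metric has no nontrivial Killing tensors, which decides nothing for a given metric. Much recent work, e.g.\ \cite{Ea,MN,DN}, treats symmetric spaces. For the skew-symmetric analogue, the Killing forms, parallelism on compact K\"ahler manifolds has long been known \cite{Yam}. For symmetric tensors we have found no answer in the literature, even in rank two on a K3 surface.

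In this paper both questions are settled for K\"ahler metrics. We prove that on a compact K\"ahler manifold every Killing tensor, and every trace-free conformal Killing tensor, is parallel in each of the following cases:
\begin{itemize}
\item[(a)] the manifold is of general type, and the K\"ahler metric is arbitrary;
\item[(b)] the first Chern class vanishes, the fundamental group is finite, and the K\"ahler metric is arbitrary;
\item[(c)] the metric is Ricci-flat.
\end{itemize}
These are Theorems \ref{th:gt} and \ref{th:cy}. Theorem \ref{th:sas} is their odd-dimensional counterpart. Ricci-flat metrics with holonomy $G_2$, $\mathbf{Spin}(7)$ or the full orthogonal group are not covered.

The framework resembles that of Bobie\'nski and Nurowski \cite{BN}. They reduce $\sog(5)$ to the irreducible $\sog(3)$ by a symmetric cubic tensor, and show that this tensor is Killing exactly when it is parallel for a metric connection with skew-symmetric torsion. The point is that the Killing operator does not see such a torsion, so it can be computed with a connection preserving the reduction. They also single out a bundle of complex null directions, and read off the integrability of its $CR$ structure from the torsion and curvature of that connection. We work in the opposite direction, and use the first of these ideas in the Sasakian case. We start with a reduction, to $\ug(n)$, which has such a {\it characteristic connection}, and ask which tensors are Killing. First we split the Killing equation under the centre of $\ug(n)$. Then we differentiate its extreme component along the null directions of type $(0,1)$, on which torsion and curvature vanish. The answer has the same form as in \cite{BN}: a tensor is Killing exactly when it is parallel for the characteristic connection.

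The case of a Riemann surface shows what to expect. A real trace-free tensor of rank $k>0$ is then $A+\bar A$ with $A=a\,\der\bar z^k$. The conformal Killing equation says that $\nabla_{\bar z}A=0$. After raising indices, $A$ is a holomorphic section of the $k$-th power of the tangent bundle, and there are no such sections if the genus is at least two. This is Kolokoltsov's argument. In higher dimensions there are two new difficulties. Only the {\it symmetrised} antiholomorphic derivative of $A$ vanishes, so $A$ need not be holomorphic. Moreover, trace-free tensors have components of mixed type. We show that a suitable iterated antiholomorphic derivative of the lowest component is nonzero and holomorphic, and that it has at least as many upper indices as lower ones.

All manifolds are connected and of real dimension at least three, and all tensor fields are smooth. Tensors may be complex valued, and the metric $g$ is extended complex bilinearly. A symmetric tensor $K$ is identified with the polynomial $K(v)=K(v,\dots,v)$. The Hermitian product of tensors is denoted by $\langle\cdot,\cdot\rangle$, and the $L^2$ norm by $\|\cdot\|$.

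\section{Symmetric tensors and null directions}

Let $(E,g)$ be a Euclidean space with $\dim E\geq3$, of one of the two forms
$$E=H\qquad\text{or}\qquad E=H\oplus\bbR\xi.$$
Here $H$ has dimension $2n$ and carries an orthogonal complex structure $\varphi$. In the second case $\xi$ is a unit vector orthogonal to $H$, and we put $\varphi\xi=0$ and $\eta=g(\xi,\cdot)$. Let $H^{1,0}$ and $H^{0,1}$ be the eigenspaces of $\varphi$ for $i$ and $-i$. A complex vector will always be written as
\begin{equation}\label{eq:v}
v=u+w+t\xi,\qquad u\in H^{1,0},\quad w\in H^{0,1},\quad t\in\bbC.
\end{equation}
In the first case all terms containing $\xi$, $\eta$ or $t$ are to be omitted.

The null cone
$$\cN=\{v:\ g(v,v)=2g(u,w)+t^2=0\}$$
is irreducible, because $\dim E\geq3$. A polynomial vanishes on $\cN$ iff it is divisible by $g$. Every symmetric tensor of rank $k$ is uniquely of the form $K^\circ+gK'$ with $K^\circ$ trace-free, and the two summands are orthogonal. Hence an element of the space $\cS^k$ of trace-free symmetric tensors of rank $k$ is determined by its values on any nonempty Zariski open subset of $\cN$.

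\begin{definition}
A covariant tensor $B$ has \emph{weight} $\ell$ if
$$B(e^{s\varphi}v_1,\dots,e^{s\varphi}v_k)=e^{i\ell s}B(v_1,\dots,v_k)\qquad\forall s\in\bbR.$$
\end{definition}

Thus each argument of type $(1,0)$ contributes $1$ to the weight, each argument of type $(0,1)$ contributes $-1$, and $\xi$ contributes $0$. Every $K\in\cS^k$ is a finite sum $K=\sum K_\ell$, with $K_\ell\in\cS^k$ of weight $\ell$. Complex conjugation reverses the sign of the weight.

The next lemma is an instance of the standard symbol criterion for a system of finite type \cite{Sp}.

\begin{lemma}\label{lem:null}
For every $k$ there is an integer $N\geq1$ with the following property. If a linear map $B:\bgs^NH^{0,1}\to\cS^k$ satisfies
\begin{equation}\label{eq:symb}
B(wP)(v)=0\qquad\forall\, v=u+w+t\xi\in\cN,\quad\forall\, P\in\bgs^{N-1}H^{0,1},
\end{equation}
then $B=0$.
\end{lemma}

\begin{proof}
Let $r=\dim\cS^k$. Call $v_1,\dots,v_r\in\cN$ a determining system if the only element of $\cS^k$ vanishing at all $v_i$ is zero. Every nonempty Zariski open subset of $\cN$ contains such a system. Let $I$ be the ideal of the symmetric algebra of $H^{0,1}$ generated by the products $w_1\cdots w_r$ of the $(0,1)$-parts of all determining systems.

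We view this algebra as the algebra of polynomials on $(H^{0,1})^*$. Let $0\neq\zeta\in(H^{0,1})^*$. The open set $\{v\in\cN:\zeta(w)\neq0\}$ is nonempty, since $H^{0,1}\subset\cN$. It contains a determining system, so $\zeta$ is not a common zero of $I$. By the Nullstellensatz, $\bgs^NH^{0,1}\subset I$ for some $N\geq r$.

Hence $\bgs^NH^{0,1}$ is spanned by products $Q=w_1\cdots w_rP'$ coming from determining systems. Each $w_i$ divides $Q$, so (\ref{eq:symb}) gives $B(Q)(v_i)=0$ for all $i$. Therefore $B(Q)=0$.
\end{proof}

\section{Characteristic connection}

\subsection{The two geometries}
We consider two kinds of Riemannian manifolds $(M,g)$ whose tangent spaces have the structure described above. The Levi-Civita connection is denoted by $\nabla^g$, and $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ for any connection.

On a {\it K\"ahler} manifold we take $H=TM$, and $\varphi$ is the complex structure. The characteristic connection is $\nabla=\nabla^g$.

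On a {\it Sasakian} manifold $\xi$ is the Reeb field and $H=\ker\eta$. Our conventions are
$$\nabla^g_X\xi=-\varphi X,\qquad \der\eta(X,Y)=2g(X,\varphi Y).$$
The characteristic connection \cite{FI} is
$$g(\nabla_XY,Z)=g(\nabla^g_XY,Z)+\tfrac12T(X,Y,Z),\qquad T=\eta\wedge\der\eta.$$
It preserves $g$, $\xi$ and $\varphi$. For sections $X,Y$ of $H$ the definition gives
\begin{equation}\label{eq:nabla}
\nabla_XY=(\nabla^g_XY)_H,\qquad\nabla_\xi Y=[\xi,Y]-2\varphi Y.
\end{equation}
Consequently, on a tensor field of weight $\ell$,
\begin{equation}\label{eq:xi}
\nabla_\xi B=\Lie_\xi B+2i\ell B.
\end{equation}

The local quotients of $M$ by the flow of $\xi$ are K\"ahler \cite{BG}. By (\ref{eq:nabla}), the connection $D=\nabla+2\eta\otimes\varphi$ is, on $H$, the pull-back of their Levi-Civita connection. It agrees with $\nabla$ along $H$, satisfies $D_\xi=\Lie_\xi$, and has torsion $\der\eta(X,Y)\xi$ on $X,Y\in H$. Let $R$ be its curvature, that is, the transverse K\"ahler curvature. In the K\"ahler case $R$ is the curvature of $g$.

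In both geometries the Ricci identity reads
\begin{equation}\label{eq:ricci}
\nabla^2_{X,Y}B-\nabla^2_{Y,X}B=R(X,Y)B-\der\eta(X,Y)\,\Lie_\xi B,\qquad X,Y\in H^{\bbC}.
\end{equation}
We write $\nabla'B$ and $\nabla''B$ for the restrictions of $\nabla B$ to the directions $H^{1,0}$ and $H^{0,1}$. These operators change the weight by $+1$ and $-1$ respectively, and they commute with $\Lie_\xi$. Both $R$ and $\der\eta$ are of type $(1,1)$, so the right hand side of (\ref{eq:ricci}) vanishes for $X,Y\in H^{0,1}$. This gives the following proposition.

\begin{proposition}\label{pr:flat}
For every tensor field $A$ and every $j$, the tensor $(\nabla'')^jA$ is symmetric in its $j$ derivative indices.
\end{proposition}

\subsection{The Killing equation}
Since $T(v,v,\cdot)=0$, every symmetric tensor field $K$ satisfies
\begin{equation}\label{eq:same}
(\nabla^g_vK)(v)=(\nabla_vK)(v).
\end{equation}
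This observation, used in \cite{BN} for a cubic tensor, allows us to state the usual definitions in terms of $\nabla$.

\begin{definition}
A symmetric tensor field $K$ is a \emph{Killing tensor} if $(\nabla_vK)(v)=0$ for all $v$. It is a \emph{conformal Killing tensor} if it is trace-free and $(\nabla_vK)(v)=0$ for all complex null vectors $v$.
\end{definition}

From now on {\it parallel} means parallel for $\nabla$. Parallel symmetric tensors are Killing. For the converse it is enough to study the conformal equation.

\begin{lemma}\label{lem:red}
If all conformal Killing tensors on $M$ are parallel, then so are all Killing tensors.
\end{lemma}

\begin{proof}
Let $K=K^\circ+gK'$ be Killing. On null vectors $(\nabla_vK^\circ)(v)=(\nabla_vK)(v)=0$, so $K^\circ$ is conformal Killing, and hence parallel. Then $g(v,v)(\nabla_vK')(v)=0$ for all $v$. Thus $K'$ is a Killing tensor of smaller rank, and we conclude by induction.
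\end{proof}

\subsection{Ricci tensor and an integral formula}
Let $Z_1,\dots,Z_n$ be a local frame of $H^{1,0}$ with $g(Z_a,\bar Z_b)=\delta_{ab}$. The torsion is skew-symmetric, so the Riemannian divergence of a vector field $Y$ equals the trace of $\nabla Y$. Also, $\nabla$ preserves $H^{1,0}$ and $H^{0,1}$. If $M$ is compact, it follows that
\begin{equation}\label{eq:div}
\int_M\sum_a(\nabla_{\bar Z_a}\alpha)(Z_a)=0,\qquad\int_M\sum_a(\nabla_{Z_a}\alpha)(\bar Z_a)=0
\end{equation}
for every 1-form $\alpha$. In particular, for tensor fields $C$ and $S$,
\begin{equation}\label{eq:parts}
\nabla'S=0\quad\Longrightarrow\quad\int_M\langle\nabla''C,S\rangle=0.
\end{equation}

We say that $M$ has {\it transverse Einstein constant} $\lambda$ if the Ricci tensor of $R$ equals $\lambda g$ on $H$. In the K\"ahler case this means $Ric=\lambda g$. In the Sasakian case it means that $M$ is $\eta$-Einstein, with
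$$Ric=(\lambda-2)g+(2n+2-\lambda)\,\eta\otimes\eta.$$
The following formula is of Bochner type. Its K\"ahler case is classical \cite{Ko}.

\begin{lemma}\label{lem:boch}
Let $M$ be compact, with transverse Einstein constant $\lambda$. Let $B$ be a tensor field of weight $\ell$ with $\Lie_\xi B=imB$, $m\in\bbR$, where $m=0$ in the K\"ahler case. Then
\begin{equation}\label{eq:boch}
\|\nabla'B\|^2-\|\nabla''B\|^2=-(\lambda\ell+2nm)\,\|B\|^2.
\end{equation}
\end{lemma}

\begin{proof}
The endomorphism $\sum_aR(Z_a,\bar Z_a)$ equals $\lambda$ on $H^{1,0}$ and $-\lambda$ on $H^{0,1}$, and it kills $\xi$. So it acts on $B$ as multiplication by $-\lambda\ell$. In the Sasakian case $\sum_a\der\eta(Z_a,\bar Z_a)=-2in$. Thus (\ref{eq:ricci}) gives
$$\sum_a\big(\nabla^2_{Z_a,\bar Z_a}B-\nabla^2_{\bar Z_a,Z_a}B\big)=-(\lambda\ell+2nm)B.$$
Take the Hermitian product with $B$ and integrate by parts using (\ref{eq:div}).
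\end{proof}

\section{The component of lowest weight}

In this section $M$ need not be compact, and no condition is imposed on its curvature.

Let $K=\sum K_\ell$ be a conformal Killing tensor of rank $k$. With $v$ as in (\ref{eq:v}) we have $\nabla_v=\nabla_u+\nabla_w+t\nabla_\xi$. The null cone is invariant under $e^{s\varphi}$, so the terms of each weight in $(\nabla_vK)(v)$ vanish on it separately. Thus, for every $\ell$,
\begin{equation}\label{eq:split}
(\nabla_wK_{\ell+1})(v)+t\,(\nabla_\xi K_\ell)(v)+(\nabla_uK_{\ell-1})(v)=0\qquad\forall v\in\cN.
\end{equation}
On surfaces this is the splitting of the geodesic vector field used by Guillemin and Kazhdan \cite{GK}. On complex projective space, Killing tensors are split by type in \cite{Ea}.

Suppose that $K\not\equiv0$. Its {\it lowest weight} is the least $\ell$ with $K_\ell\not\equiv0$. Put $A=K_\ell$. Equation (\ref{eq:split}), with $\ell-1$ in place of $\ell$, becomes
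\begin{equation}\label{eq:low}
(\nabla_wA)(v)=0\qquad\forall v\in\cN.
\end{equation}
This says that $\nabla''A$ is a section of a certain subbundle of $(H^{0,1})^*\otimes\cS^k$. The subbundle is defined by $g$ and $\varphi$ alone, so it is preserved by $\nabla$. Hence the derivatives of $\nabla''A$ satisfy the same algebraic condition.

Let $N$ be given by Lemma \ref{lem:null}; it depends only on $k$ and $\dim M$. By Proposition \ref{pr:flat}, the value of $(\nabla'')^NA$ at any point is a linear map $\bgs^NH^{0,1}\to\cS^k$. We have just seen that it satisfies (\ref{eq:symb}). Therefore
$$(\nabla'')^NA\equiv0.$$
Taking the last derivative which does not vanish identically, we obtain the following proposition.

\begin{proposition}\label{pr:top}
Let $K\not\equiv0$ be a conformal Killing tensor on a K\"ahler or Sasakian manifold, with lowest weight $\ell$. Then there is an integer $j\geq0$ such that the tensor field $B=(\nabla'')^jK_\ell$, of weight $\ell-j$, satisfies
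$$B\not\equiv0,\qquad\nabla''B\equiv0.$$
\end{proposition}

\begin{remark}\label{rk:hol}
Let $M$ be K\"ahler, with holomorphic tangent bundle $\cT=H^{1,0}$. Then $K_\ell$ is of a pure type $(p,q)$, with $p+q=k$ and $p-q=\ell$. The metric gives a parallel isomorphism $(H^{0,1})^*\cong\cT$, and $\nabla''=\bar\partial$ on tensor products of $\cT$ and $\cT^*$. So $B$ is a nonzero {\it holomorphic} section of
$$\cT^{\otimes(q+j)}\otimes(\cT^*)^{\otimes p}.$$
The space of such sections does not depend on the metric.
\end{remark}

\section{Killing tensors on K\"ahler manifolds}

The real and imaginary parts of a conformal Killing tensor are again conformal Killing. Let $K\not\equiv0$ be real. Then $K_{-\ell}=\overline{K_\ell}$, so its lowest weight satisfies $\ell\leq0$. We will use the following observation twice:
\begin{equation}\label{eq:obs}
\text{if $K$ is real and $\ell=j=0$ in Proposition \ref{pr:top}, then $\nabla K=0$.}
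\end{equation}
Indeed, in this case $K=K_0$ and $\nabla''K=0$, and conjugation gives $\nabla'K=0$.

\subsection{Manifolds of general type}
For a real $K$ we have $q+j-p=j-\ell\geq0$, with equality only if $\ell=j=0$. Together with Remark \ref{rk:hol} and Lemma \ref{lem:red}, this proves a general criterion.

\begin{proposition}\label{pr:crit}
Let $M$ be a complex manifold such that
\begin{equation}\label{eq:van}
H^0\big(M,\cT^{\otimes a}\otimes(\cT^*)^{\otimes b}\big)=0\qquad\text{whenever } a>b.
\end{equation}
Then, for every K\"ahler metric on $M$, all conformal Killing tensors and all Killing tensors are parallel.
\end{proposition}

If the canonical bundle is ample, (\ref{eq:van}) is a theorem of Kobayashi \cite{Ko}. It also follows from (\ref{eq:boch}) applied to the K\"ahler--Einstein metric. The extension to all manifolds of general type is a known consequence of semistability, and we include the argument.

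\begin{lemma}\label{lem:gt}
A compact K\"ahler manifold of general type satisfies (\ref{eq:van}).
\end{lemma}

\begin{proof}
Such a manifold is Moishezon and K\"ahler, hence projective. By \cite{BCHM} it has a canonical model $X$. This is a normal projective variety with canonical singularities and ample $K_X$, together with a birational map $M\dashrightarrow X$ whose inverse contracts no divisor. So there is a smooth open set $U\subset X$, with complement of codimension at least two, which is isomorphic to a dense open subset of $M$.

By \cite[Theorem A]{Gu}, the tangent sheaf of a variety with canonical singularities and ample $K_X$ is slope semistable with respect to $K_X$. By Flenner's theorem \cite{Fl}, a semistable torsion-free sheaf on a normal complex projective variety stays semistable on a general complete intersection curve $C$ cut out by sufficiently high multiples of the polarisation. Such a curve is smooth and lies in $U$. Thus $\cT|_C$ is semistable, of degree $-K_X\cdot C<0$.

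In characteristic zero, duals and tensor products of semistable bundles on a curve are semistable \cite[Theorem 3.1.4]{HL}. Hence for $a>b$ the bundle $\cT^{\otimes a}\otimes(\cT^*)^{\otimes b}|_C$ is semistable of negative degree, and has no nonzero sections. A holomorphic tensor field of this type therefore vanishes on every general $C$, and so on $M$.
\end{proof}

Proposition \ref{pr:crit} and Lemma \ref{lem:gt} give the first main result.

\begin{theorem}\label{th:gt}
Let $M$ be a compact complex manifold of general type and let $g$ be any K\"ahler metric on $M$. Then all conformal Killing tensors and all Killing tensors of $g$, of all ranks, are parallel.
\end{theorem}

\begin{remark}
Holomorphic tensor fields extend across analytic subsets of codimension at least two. So the conclusion also holds for every K\"ahler metric, complete or not, defined on the complement of such a subset in a compact K\"ahler manifold of general type.
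\end{remark}

\subsection{Manifolds with vanishing first Chern class}
Now let $(M,g)$ be compact K\"ahler with $c_1(M)=0$ in $H^2(M,\bbR)$. Condition (\ref{eq:van}) fails here, since a power of the anticanonical bundle is trivial. We exclude $j>0$ by integration instead.

By Yau's theorem \cite{Yau} there is a Ricci-flat K\"ahler metric $g_0$ on $M$. Lemma \ref{lem:boch} with $\lambda=0$ shows that every holomorphic tensor field is parallel for $g_0$.

\begin{lemma}\label{lem:j0}
Let $K\not\equiv0$ be a conformal Killing tensor of $g$, with lowest weight $\ell$. Then $j=0$ in Proposition \ref{pr:top}. Thus $K_\ell$ is a holomorphic section of $\bgs^q\cT\otimes\bgs^p\cT^*$.
\end{lemma}

\begin{proof}
Suppose that $j\geq1$. Then $B=\nabla''C$, where $C=(\nabla'')^{j-1}K_\ell$ is a smooth section of $F=\cT^{\otimes(q+j-1)}\otimes(\cT^*)^{\otimes p}$. As a section of $\cT\otimes F$,
$$B=\sum_aZ_a\otimes\nabla_{\bar Z_a}C,$$
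where the frame and the connection are those of $g$.

The tensor $B$ is holomorphic, hence parallel for $g_0$. Let $\tau=\langle\,\cdot\,,B\rangle_{g_0}$. This section of $\cT^*\otimes F^*$ is parallel for $g_0$, hence holomorphic, and $\tau(B)$ is a positive constant.

Consider the $(1,0)$-form $\alpha(Z)=\tau(Z\otimes C)$. Since $\tau$ is holomorphic, $\nabla''\tau=0$ for the connection of $g$. Therefore
$$\tau(B)=\sum_a\tau(Z_a\otimes\nabla_{\bar Z_a}C)=\sum_a(\nabla_{\bar Z_a}\alpha)(Z_a).$$
By (\ref{eq:div}) the right hand side has integral zero, which is a contradiction.
\end{proof}

\begin{theorem}\label{th:cy}
Let $(M,g)$ be a compact K\"ahler manifold with $c_1(M)=0$. Assume that
\begin{itemize}
\item[i)] $g$ is Ricci-flat, or
\item[ii)] the fundamental group of $M$ is finite.
\end{itemize}
Then all conformal Killing tensors and all Killing tensors of $g$, of all ranks, are parallel.
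\end{theorem}

\begin{proof}
By Lemma \ref{lem:red} it suffices to consider a conformal Killing tensor $K\not\equiv0$.

In case i) we take $g_0=g$. By Lemma \ref{lem:j0} the lowest component $K_\ell$ is holomorphic, hence parallel. So $K-K_\ell$ is a conformal Killing tensor with fewer nonzero components, and we conclude by induction.

In case ii) we may assume that $K$ is real. The universal cover of $M$ is compact. By the decomposition theorem \cite{Be}, the restricted holonomy group of $g_0$ is a product $G=\prod G_i$ acting on $\cT_x=\bigoplus V_i$. Here $\dim_\bbC V_i\geq2$, and $G_i$ is the special unitary or the compact symplectic group of $V_i$. We have
$$\bgs^p\cT_x=\bigoplus_{\sum p_i=p}\ \bigotimes_i\bgs^{p_i}V_i.$$
The symmetric powers of $V_i$ are irreducible under $G_i$ and have pairwise different dimensions. Hence the summands above are irreducible, and different multi-indices $(p_i)$ give inequivalent representations of $G$.

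By Lemma \ref{lem:j0}, $K_\ell$ is holomorphic, so it is parallel for $g_0$. Its value at $x$ is thus a nonzero $G$-equivariant map $\bgs^p\cT_x\to\bgs^q\cT_x$. Schur's lemma forces $p=q$. Thus $\ell=j=0$, and (\ref{eq:obs}) applies.
\end{proof}

\section{Killing tensors on Sasakian manifolds}

Here the torsion is nonzero, and the characteristic connection cannot be replaced by the Levi-Civita one. For example, $\eta$ is Killing and $\nabla^g\eta\neq0$. A new feature is that $K$ may oscillate along the Reeb flow. We control this by comparing the two ends of its weight decomposition.

\begin{theorem}\label{th:sas}
Let $M$ be a compact $\eta$-Einstein Sasakian manifold with transverse Einstein constant $\lambda\leq0$. A symmetric tensor field on $M$ is Killing if and only if it is parallel for the characteristic connection. Every conformal Killing tensor is parallel for this connection as well.
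\end{theorem}

\begin{proof}
By (\ref{eq:same}) and Lemma \ref{lem:red}, only the last statement needs a proof. The closure of the Reeb flow in the isometry group is a torus preserving the whole structure. The Fourier components of a conformal Killing tensor with respect to this torus are conformal Killing, and it suffices to show that each of them is parallel. So we assume that $K\not\equiv0$ and
$$\Lie_\xi K=imK,\qquad m\in\bbR.$$

Let $\ell$ and $\ell'$ be the lowest and the highest weight of $K$. Then $\bar K$ has lowest weight $-\ell'$ and satisfies $\Lie_\xi\bar K=-im\bar K$. Proposition \ref{pr:top} gives nonzero tensor fields
$$B=(\nabla'')^jK_\ell,\qquad B'=(\nabla'')^{j'}\overline{K_{\ell'}},$$
both annihilated by $\nabla''$. Their weights are $\ell-j$ and $-\ell'-j'$. Applying (\ref{eq:boch}) to them we get
\begin{equation}\label{eq:two}
\lambda(\ell-j)+2nm\leq0,\qquad\lambda(-\ell'-j')-2nm\leq0.
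\end{equation}

Suppose first that $\lambda<0$. The sum of these inequalities gives $\ell'-\ell+j+j'\leq0$. Hence $\ell'=\ell$ and $j=j'=0$. Thus $K=K_\ell$ and $\nabla''K=\nabla''\bar K=0$, so $\nabla'K=0$ as well. The conformal Killing equation reduces to $t(\nabla_\xi K)(v)=0$ on $\cN$. The set $\{t\neq0\}$ is nonempty and open in $\cN$, so $\nabla_\xi K=0$. Therefore $K$ is parallel.

Now let $\lambda=0$. Then (\ref{eq:two}) gives $m=0$, and (\ref{eq:boch}) gives $\nabla'B=0$. If $j\geq1$, then $B=\nabla''C$ for some $C$, and (\ref{eq:parts}) yields $\|B\|^2=0$. So $j=0$, and $A=K_\ell$ satisfies $\nabla'A=\nabla''A=0$. By (\ref{eq:xi}), $\nabla_\xi A=2i\ell A$. Since $K_{\ell-1}=0$, equation (\ref{eq:split}) reads
\begin{equation}\label{eq:next}
(\nabla_wK_{\ell+1})(v)+2i\ell\,tA(v)=0\qquad\forall v\in\cN.
\end{equation}

Let $S$ be the trace-free part of the symmetric product $\eta A$. It is not identically zero, because $S(v)=tA(v)$ on $\cN$. It satisfies $\nabla'S=0$. The left hand side of (\ref{eq:next}), as a polynomial in $v$, is divisible by $g$, so it is orthogonal to $S$. This means that
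$$\langle\nabla''K_{\ell+1},S\rangle+2i\ell\,\langle S,S\rangle=0.$$
Integrating and using (\ref{eq:parts}), we obtain $\ell=0$. The same argument applied to $\bar K$ gives $\ell'=0$. Hence $K=A$ and $\nabla_\xi K=0$, so $K$ is parallel.
\end{proof}

\begin{remark}
The theorem applies to the standard Sasakian circle bundles over polarised Calabi--Yau manifolds, and to the circle bundles of the canonical bundles of negative K\"ahler--Einstein manifolds \cite{BG}.
\end{remark}

\section{Absence of polynomial integrals}

\subsection{Geodesic flows and mechanical systems}
We return to a compact K\"ahler manifold of complex dimension $n\geq2$. Its geodesic flow has $2n$ degrees of freedom.

\begin{corollary}
Let $g$ be a nonflat metric as in Theorem \ref{th:gt} or Theorem \ref{th:cy}. Then its geodesic flow has at most $2n-1$ independent integrals polynomial in the velocities. In particular, it is not completely integrable by such integrals.
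\end{corollary}

\begin{proof}
The homogeneous parts of a polynomial integral are Killing tensors, hence parallel. So the integral restricts to a holonomy invariant polynomial on $T_xM\cong\bbR^{2n}$. The holonomy group has positive dimension, so any $2n$ such polynomials have vanishing Jacobian and are algebraically dependent. By parallel transport, the same algebraic relation holds on all of $TM$.
\end{proof}

In the irreducible case no nontrivial integral exists at all, even on a single energy level and in the presence of forces.

\begin{corollary}\label{cor:irr}
Let $M$ be a simply connected compact complex manifold which is not biholomorphic to a product of manifolds of positive dimension. Assume that $M$ is of general type or that $c_1(M)=0$. Then every K\"ahler metric $g$ on $M$ has the following properties.
\begin{enumerate}
\item There are no nonzero conformal Killing tensors of positive rank. Every Killing tensor is a constant multiple of a power of $g$.
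\item Let $V$ be a smooth real function, $\Omega$ a skew-symmetric endomorphism of $TM$, and $h>\max V$. Consider the motions
$$\nabla_{\dot\gamma}\dot\gamma=-\operatorname{grad}V+\Omega\dot\gamma$$
on the level $\tfrac12g(v,v)+V=h$. Every first integral on this level which is polynomial in $v$, with smooth coefficients, is constant.
\item Every scalar differential operator commuting with the Laplacian is a polynomial in the Laplacian.
\end{enumerate}
\end{corollary}

\begin{proof}
By de Rham's theorem for K\"ahler manifolds, $g$ is irreducible. It is not symmetric, since simply connected compact Hermitian symmetric spaces have $c_1>0$. By the theorem of Berger and Simons \cite{Si}, its holonomy group is transitive on the unit sphere. So every parallel symmetric tensor is a multiple of a power of $g$. Now (1) follows from Theorems \ref{th:gt} and \ref{th:cy}.

For (2), note that $g(v,v)=2(h-V)$ on the level. So an integral can be written there as $F=F_0+\dots+F_k$, with $F_l$ trace-free of rank $l$ and $F_k\not\equiv0$, unless $F=0$. Its derivative along the motions is $(\nabla_vF_k)(v)$ plus a polynomial of degree at most $k$. This derivative vanishes on a sphere of positive radius in each tangent space. Its spherical harmonic of degree $k+1$ is the trace-free part of $(\nabla_vF_k)(v)$, which therefore vanishes. Thus $F_k$ is conformal Killing. By (1), $k=0$ and $F$ is constant.

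For (3), the principal symbol of such an operator Poisson commutes with that of the Laplacian, so it is a Killing tensor. By (1) we can lower the order by subtracting a multiple of a power of the Laplacian, and we conclude by induction.
\end{proof}

\begin{remark}
Corollary \ref{cor:irr} applies to every K\"ahler metric on a K3 surface, on a simply connected Calabi--Yau manifold with holonomy $\sug(n)$ or $\spg(n/2)$, and on a smooth hypersurface of degree at least $n+2$ in $\bbC P^{n+1}$.
\end{remark}

\subsection{Examples}
The following examples show the role of the hypotheses.

\begin{enumerate}
\item Let $(C_1,g_1)$ and $(C_2,g_2)$ be closed hyperbolic Riemann surfaces, and let $f>0$ be a nonconstant function on $C_1$. The metric $g_1+f^2g_2$ on $C_1\times C_2$ is Hermitian, and Clairaut's integral $f^4g_2$ is a Killing tensor. Its nonzero eigenvalue $f^2$ is not constant, so it is not parallel for any metric connection. Hence `K\"ahler' cannot be weakened to `Hermitian' in Theorem \ref{th:gt}. If $f$ is $C^2$-close to $1$, the Ricci curvature is negative. So the sign of the Ricci curvature alone does not give Bochner's theorem in rank two.
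\item The product of a flat complex torus with the torus $e^{f(x)}(\der x^2+\der y^2)$, where $f$ is periodic and nonconstant, is K\"ahler with $c_1=0$. It has the nonparallel Killing field $\partial_y$. So in Theorem \ref{th:cy} one cannot drop both i) and ii).
\item The spaces $\bbC P^n$ and $S^{2n+1}$ have $\lambda>0$, and they have Killing fields of nonconstant length. The same is true of the noncompact Ricci-flat space $\bbC^n$, apart from the sign of $\lambda$.
\end{enumerate}

\section{Acknowledgements}
The use of a connection with skew-symmetric torsion to read the Killing equation in the Sasakian case was suggested by \cite{BN}. The idea of extracting a holomorphic object from the extreme coefficient of a polynomial integral goes back to Birkhoff, and its global use on surfaces is due to Kolokoltsov \cite{Kol}.

\begin{thebibliography}{99}

\bibitem{Be} A. Beauville, Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle, {\it J. Differential Geom.} {\bf 18} (1983), 755--782.

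\bibitem{BCHM} C. Birkar, P. Cascini, C. D. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, {\it J. Amer. Math. Soc.} {\bf 23} (2010), 405--468.

\bibitem{BN} M. Bobie\'nski, P. Nurowski, Irreducible $\sog(3)$ geometry in dimension five, {\it J. Reine Angew. Math.} {\bf 605} (2007), 51--93; arXiv:math/0507152.

\bibitem{Bo} S. Bochner, Vector fields and Ricci curvature, {\it Bull. Amer. Math. Soc.} {\bf 52} (1946), 776--797.

\bibitem{BG} C. P. Boyer, K. Galicki, {\it Sasakian Geometry}, Oxford University Press, 2008.

\bibitem{DS} N. S. Dairbekov, V. A. Sharafutdinov, On conformal Killing symmetric tensor fields on Riemannian manifolds, {\it Siberian Adv. Math.} {\bf 21} (2011), 1--41.

\bibitem{DN} O. Dearricott, Y. Nikolayevsky, Killing tensors on projective spaces, arXiv:2607.05819.

\bibitem{Ea} M. Eastwood, Killing tensors on complex projective space, arXiv:2309.00589.

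\bibitem{Fl} H. Flenner, Restrictions of semistable bundles on projective varieties, {\it Comment. Math. Helv.} {\bf 59} (1984), 635--650.

\bibitem{FI} Th. Friedrich, S. Ivanov, Parallel spinors and connections with skew-symmetric torsion in string theory, {\it Asian J. Math.} {\bf 6} (2002), 303--335.

\bibitem{Gu} H. Guenancia, Semistability of the tangent sheaf of singular varieties, {\it Algebr. Geom.} {\bf 3} (2016), 508--542.

\bibitem{GK} V. Guillemin, D. Kazhdan, Some inverse spectral results for negatively curved 2-manifolds, {\it Topology} {\bf 19} (1980), 301--312.

\bibitem{HMS} K. Heil, A. Moroianu, U. Semmelmann, Killing and conformal Killing tensors, {\it J. Geom. Phys.} {\bf 106} (2016), 383--400.

\bibitem{HL} D. Huybrechts, M. Lehn, {\it The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{Ko} S. Kobayashi, The first Chern class and holomorphic tensor fields, {\it Nagoya Math. J.} {\bf 77} (1980), 5--11.

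\bibitem{Kol} V. N. Kolokoltsov, Geodesic flows on two-dimensional manifolds with an additional first integral that is polynomial in the velocities, {\it Math. USSR-Izv.} {\bf 21} (1983), 291--306.

\bibitem{Koz} V. V. Kozlov, Topological obstructions to the integrability of natural mechanical systems, {\it Soviet Math. Dokl.} {\bf 20} (1979), 1413--1415.

\bibitem{KM} B. Kruglikov, V. S. Matveev, The geodesic flow of a generic metric does not admit nontrivial integrals polynomial in momenta, {\it Nonlinearity} {\bf 29} (2016), 1755--1768.

\bibitem{MN} V. S. Matveev, Y. Nikolayevsky, On Killing tensors on Riemannian symmetric spaces, arXiv:2604.27950.

\bibitem{Si} J. Simons, On the transitivity of holonomy systems, {\it Ann. of Math.} {\bf 76} (1962), 213--234.

\bibitem{Sp} D. C. Spencer, Overdetermined systems of linear partial differential equations, {\it Bull. Amer. Math. Soc.} {\bf 75} (1969), 179--239.

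\bibitem{Ta} I. A. Taimanov, Topological obstructions to integrability of geodesic flows on non-simply-connected manifolds, {\it Math. USSR-Izv.} {\bf 30} (1988), 403--409.

\bibitem{Yam} S. Yamaguchi, On a Killing $p$-form in a compact K\"ahlerian manifold, {\it Tensor (N.S.)} {\bf 29} (1975), 274--276.

\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I, {\it Comm. Pure Appl. Math.} {\bf 31} (1978), 339--411.

\end{thebibliography}

\end{document}
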